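# Periodicity and thick subcategories for commutative ring spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the thick subcategories of perfect modules over every commutative ring spectrum with Noetherian homotopy. For arbitrary commutative ring spectra we prove a periodicity theorem and Balmer's nerves of steel condition. As a consequence, stratification of their module categories descends with no injectivity hypothesis on spectra.

## 1. Introduction

Gómez's fiberwise criterion [Go, Theorem 1.2] descends stratification along functors that are jointly injective on Balmer spectra. To apply it one must first understand the spectrum, which has so far been done example by example. We determine the spectrum for all $\mathbb E_\infty$-rings with Noetherian homotopy.

**Theorem A.** Let $R$ be an $\mathbb E_\infty$-ring with $\pi_*R$ Noetherian. Then $M\mapsto \operatorname{Supp}\pi_*M$ induces a bijection between thick subcategories of $\operatorname{Perf}(R)$ and specialization closed subsets of $\operatorname{Spec}^h\pi_*R$. Balmer's comparison map
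$$\rho\colon \operatorname{Spc}\operatorname{Perf}(R)\to\operatorname{Spec}^h\pi_*R$$
is a homeomorphism.

The next two theorems have no finiteness hypothesis. Call a self-map $f\colon\Sigma^dX\to X$ *central* if $d$ is even and $f\otimes1-1\otimes f$ is nilpotent on $X\otimes X$. Fix a prime $p$, and call $X$ *torsion* if $p$ is nilpotent on it.

**Theorem B (periodicity).** Let $R$ be any $\mathbb E_\infty$-ring, and let $X,Z$ be perfect $R$-modules.

1. If $X$ is torsion and $X\notin\operatorname{thick}(Z)$, then $X$ has a non-nilpotent central self-map $f$ such that $f\otimes Z$ is nilpotent.
2. If $Z$ is torsion, then $\operatorname{thick}(Z)$ is generated by a *generalized Moore module* $R/(p,f_1,\dots,f_r)$, that is, an iterated cofiber of central self-maps starting from $R/p$.

**Theorem C (nerves of steel).** For every $\mathbb E_\infty$-ring $R$, the map from the homological spectrum of $\operatorname{Perf}(R)$ to its Balmer spectrum is a bijection.

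**Corollary D.** Let $R$ be an $\mathbb E_\infty$-ring with weakly Noetherian Balmer spectrum. Let $f_i\colon\operatorname{Mod}(R)\to\mathcal T_i$ be geometric functors to stratified categories, with right adjoints $g_i$. If $R\in\operatorname{Loc}(\bigoplus_i g_i\mathbb 1)$, then $\operatorname{Mod}(R)$ is stratified. When $\pi_*R$ is Noetherian, the hypothesis on the spectrum is automatic, and the localizing subcategories then correspond to the subsets of $\operatorname{Spec}^h\pi_*R$.

### Previous results

Hovey, Palmieri and Strickland [HPS, Chapter 6] derived the classification in Theorem A from a minimality conjecture. It was known unconditionally for:

- discrete rings (Hopkins and Neeman [Ne]);
- rational $R$ (Mathew [Ma, Theorem 1.4]);
- $\pi_*R$ even and regular (see Dell'Ambrogio–Stanley [DS]);
- families treated by descent, such as cochains on various classifying spaces and $H$-spaces [BCHV], and examples from finite flat groupoids [La].

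For the sphere, Theorem B is due to Hopkins and Smith [HS], and we use their theorem. Sanders [Sa] introduced iterated self-maps as a way to approximate general Balmer spectra.

The nerves of steel condition fails for general rigid tt-categories, by Barthel–Hyslop–Ramzi [BHR]. Hyslop proved it for rational $\mathbb E_\infty$-rings [Hy, Theorem 4.12].

We quote the theorems of Mathew and Hyslop in characteristic zero. Our work concerns positive residue characteristic, at all chromatic heights including infinity. We do not prove that every Noetherian $\mathbb E_\infty$-ring is stratified.

### Method

In [Ma] and [BSY], residue fields are built by attaching $\mathbb E_\infty$-cells. This is impossible in general: Riedel [Ri] found nilpotent classes in $\mathbb F_p$-algebras that no map to a nonzero $\mathbb E_\infty$-ring kills. We replace fields by *fat points*, rings in which every element is nilpotent or invertible. Burklund's quotients [Bu] supply enough of them.

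The key result, Theorem 5.4, says that an $\mathbb E_\infty$-algebra cannot see only part of a fat point. We prove it one cell at a time. A cell attachment is a torsor under a unipotent group, as in [Ma], so it has many invariant functions. Proposition 3.3 descends these functions by applying Jeff Smith's symmetric group idempotents on a projective line.

## 2. Conventions and quoted results

A *ring* is an $\mathbb E_m$-ring spectrum with $4\le m\le\infty$. The homotopy category of its modules is a rigidly-compactly generated tt-category, and all thick subcategories of perfect modules are ideals. Elements and primes of graded rings are homogeneous. Some constructions below lower $m$, each by at most an absolute constant. We always take $m$ large enough for the result to be a ring.

We write $\operatorname{supp}$ for Balmer support, so that $X\in\operatorname{thick}(Z)$ if and only if $\operatorname{supp}X\subseteq\operatorname{supp}Z$ [Ba1].

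A *weak ring* over $N$ is a module $B$ with a map $\eta\colon N\to B$ such that $\eta\otimes B$ is split injective. Weak rings are preserved by tensor product, base change and restriction. An element of $\pi_*N$ that kills $\eta$ acts as zero on $B$. In particular, $B=0$ if and only if $\eta=0$. So if tensoring with a filtered colimit of algebras kills $B$, then tensoring with one of its terms does.

We write $E$ for Morava $E$-theory of a height $0<n<\infty$, and $\mathfrak m\subset\pi_0E$ for its maximal ideal. We set $K(\infty)=\mathbb F_p$. We use the following results.

**(Nil)** [HS] A map from a finite spectrum to a $p$-local spectrum which is zero on $K(i)_*$ for all $0\le i\le\infty$ is smash nilpotent.

**(Per)** [HS] For $0<n<\infty$ there is a finite spectrum of type $n$ with a central self-map of positive degree which is invertible on $K(n)_*$ and zero on every other $K(i)_*$.

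**(Quot)** [Bu, Theorems 1.4 and 1.5] Let $N$ be an $\mathbb E_{m+1}$-ring and $q>m$. If the cofiber of $v\colon I\to N$ has a unital multiplication, then the cofiber of $v^{\otimes q}$ is an $\mathbb E_m$-$N$-algebra. So is $N/x^{2q}$ for every $x$ of even degree.

A ring map $N\to N'$ is a *cover* if $B\otimes_NN'\ne0$ for every nonzero weak ring $B$. It *detects nilpotence* if every map $U\to N$, with $U$ perfect and $U\to N\to N'$ null, is tensor nilpotent.

**Lemma 2.1.** Suppose $N\to N'$ detects nilpotence.

1. In an associative $N$-algebra that is perfect as a module, an element is nilpotent if it is so after base change. In particular, base change is conservative on perfect modules.
2. If $Y$ is perfect and $Y\otimes_NN'$ has a shift of $N'$ as a retract, then $N\in\operatorname{thick}(Y)$.
3. $N\to N'$ is a cover.

*Proof.* Part (1) follows by duality.

For (2), the fiber $v\colon I\to N$ of $N\to Y\otimes Y^\vee$ becomes null over $N'$. So $v^{\otimes j}=0$ for some $j$. Then $N$ is a retract of the cofiber of $v^{\otimes j}$, which lies in $\operatorname{thick}(Y)$.

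For (3), suppose $B\otimes N'=0$. Then $\eta$ dies in $B\otimes X$ for some factorization $N\to X\to N'$ with $X$ perfect. So $\eta$ factors through $B\otimes v$, where $v$ is the fiber of $N\to X$. Hence some $\eta^{\otimes j}$ is null, and therefore $\eta=0$. ∎

## 3. Descent of invariant elements

We use two elementary facts.

- If $p$ is nilpotent and $x,y$ are commuting elements with $x-y$ nilpotent, then $x^{p^j}=y^{p^j}$ for large $j$.
- For a self-map $h$ of a perfect module $U$, the modules $V$ with $h\otimes V$ nilpotent form a thick subcategory. Thus if $U\in\operatorname{thick}(Y)$ and $h\otimes Y$ is nilpotent, then $h\otimes U^\vee\otimes U$ is nilpotent, and so is $h$.

The next lemma is the argument of [HS] for $v_n$-maps.

**Lemma 3.1.** Let $f$ be a central self-map of a torsion perfect module $Y$. Every $U\in\operatorname{thick}(Y)$ has a self-map $g$ with $g\otimes1=1\otimes f^{p^j}$ on $U\otimes Y$ for some $j$. Every such $g$ is central.

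*Proof.* Call such a $g$ an *$f$-map*. The two facts show that $f$-maps are central and that $Y$ has one. Having an $f$-map passes to shifts and retracts.

Let $g,g'$ be $f$-maps of $U,U'\in\operatorname{thick}(Y)$ with the same $j$. The commuting self-maps $g^\vee\otimes1$ and $1\otimes g'$ of $U^\vee\otimes U'$ agree after tensoring with $Y$. So they agree after taking a $p$-power. Then $g'h=hg$ for every $h\colon U\to U'$, and we get a self-map $g''$ of the cofiber of $h$.

For the corresponding $j$, the map $g''\otimes1-1\otimes f^{p^j}$ is part of a map of triangles whose other two components vanish. It therefore has square zero, and a $p$-power of $g''$ is an $f$-map. ∎

The next lemma is a variant of Smith's construction [Ra, Appendix C].

**Lemma 3.2.** Let $V$ be a finite-dimensional graded $\mathbb F_p$-vector space, and let symmetric groups act on its tensor powers with Koszul signs. There are $l\geq1$ and an idempotent $e\in\mathbb F_p[\Sigma_l]$ with
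$$eV^{\otimes l}=0,\qquad e\operatorname{Ind}_{\Sigma_{l-1}}^{\Sigma_l}V^{\otimes(l-1)}\ne0 .$$

*Proof.* The partition $((p-1)t,(p-1)(t-1),\dots,p-1)$ is a $p$-core, so its central idempotent is $p$-integral. For large $t$ the partition contains a square of side $\dim V+1$. The idempotent then kills the corresponding tensor power of an integral lift of $V$, by the hook theorem [BR].

Thus some nonzero idempotent $e$ kills some $V^{\otimes l}$. Choose $l$ minimal. The restriction of $\mathbb F_p[\Sigma_l]e$ to $\Sigma_{l-1}$ is a nonzero projective module. By minimality it has a nonzero map to $V^{\otimes(l-1)}$. Now apply Frobenius reciprocity. ∎

Let $k=\mathbb F_p$ or $E$. An $\mathbb E_\infty$-map $P\to k$ has *Adams type* if every map from a perfect $P$-module to $k$ factors through a perfect $X$ with $X\otimes_Pk$ finite free over $k$. Free modules may have generators in any degrees. Both $\mathbb S\to\mathbb F_p$ and $\mathbb S\to E$ have Adams type; for the latter see [HSt, §2].

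**Proposition 3.3.** Let $P\to k$ have Adams type, and let $N$ be a ring over $P$ in which $p$ is nilpotent. Suppose $N\to N'=N\otimes_Pk$ detects nilpotence. Let $a\in\pi_dN'$ satisfy $a\otimes1=1\otimes a$ in $\pi_d(N'\otimes_NN')$. Assume that $d=0$, or that $k=\mathbb F_p$ and $4\mid d$. Then $b-a^{p^j}$ is nilpotent for some $b\in\pi_*N$ and some $j$.

*Proof.* A prime will denote base change to $N'$.

Write $k$ as a filtered colimit of perfect $P$-modules. The elements $1$ and $a$, and the relation $a\otimes1=1\otimes a$, are defined at a finite stage. The Adams type condition therefore gives a perfect $N$-module $X$ and maps $\eta\colon N\to X$ and $\alpha\colon\Sigma^dN\to X$ such that
$$X'\simeq N'\oplus Q,\qquad \eta'=(1,0),\qquad \alpha'=(a,0),$$
with $Q$ finite free. Here we use that projective $\pi_*k$-modules are free.

*Step 1: a projective line.* Let $\Gamma=\mathbb S[s]\otimes\mathbb S[z]$, where $s,z$ have weight $1$ and degrees $0,d$. This is a weight-graded $\mathbb E_2$-ring [Lu, §3.4], and it is $\mathbb E_\infty$ if $d=0$. Write $(i)$ for the shift raising weights by $i$. In graded $N\otimes\Gamma$-modules, put
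$$C=\operatorname{cofib}\big(\alpha s-\eta z\colon\Sigma^d(N\otimes\Gamma)(1)\to X\otimes\Gamma\big).$$

The graded $\mathbb F_p$-modules whose weight $i$ part is concentrated in degree $di$ form a symmetric monoidal $1$-category. So the $\mathbb E_2$-structures on $\mathbb F_p[z]$ and its truncations extend uniquely to $\mathbb E_3$- and to $\mathbb E_\infty$-structures. In both cases of the proposition, graded $N'\otimes\Gamma$-modules therefore have a symmetric monoidal homotopy category.

*Step 2: the symmetry of $C'\otimes C'$ lifts to an endomorphism of $C\otimes C$.* This is clear if $d=0$. Otherwise let $\bar\Gamma$ be the truncation of $\Gamma$ to weights at most $2$.

An $\mathbb E_t$-structure on the graded object $\mathbb S[z]/z^3$ amounts to a map from the second $\mathbb E_t$-extended power of $S^d$ to $S^{2d}$. For $4\mid d$ and $t\le3$, that extended power is $S^{2d}\wedge\mathbb{RP}^{t-1}_+$. Every map to $S^{2d}$ extends from $t=2$ to $t=3$, because $2\pi_1\mathbb S=0$. So $\bar\Gamma$ refines to an $\mathbb E_3$-ring, and $N\otimes\bar\Gamma$-modules have a braiding.

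Base change to $\bar\Gamma$ is fully faithful on the thick subcategory generated by free modules in weights $0,1,2$. This subcategory contains $C\otimes C$, so the braiding lifts to $C\otimes C$. Over $N'$ the lift is the symmetry, by the same full faithfulness and the uniqueness in Step 1.

*Step 3: a module supported on the graph of $a$.* Apply Lemma 3.2 to the graded vector space on a basis of $Q$. Lift $e$ to an idempotent of $(\mathbb Z/p^t)[\Sigma_l]$, where $p^t=0$ in $N$.

Adjacent transpositions generate $\Sigma_l$. So Step 2 lifts the action of $e$ on $C'^{\otimes l}$ to an endomorphism $\tilde e$ of $C^{\otimes l}$. The algebra of weight zero endomorphisms of $C^{\otimes l}$ is perfect over $N$. By Lemma 2.1, $\tilde e^2-\tilde e$ is nilpotent, so we may correct $\tilde e$ to an idempotent lift of $e$. Let $Y$ be its image.

We have $C'=(Q\otimes\Gamma)\oplus D$, where $D=(N'\otimes\Gamma)/(as-z)$. Decompose $C'^{\otimes l}$ by the number of factors $D$. The idempotent $e$ kills the part with no such factor. On the part with exactly one, its image is a nonzero sum of suspensions of $D$. So $Y'$ has a suspension of $D$ as a retract, and lies in the thick subcategory generated by the $D(i)$.

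*Step 4: a self-map.* We have $\pi_*D=(\pi_*N')[s]$. It follows that $as-z$ acts nilpotently on $Y'$. It also follows that, for large weights $w$, the map $s\colon Y'_w\to Y'_{w+1}$ is invertible and $Y'_w$ has a shift of $N'$ as a retract.

The $Y_w$ are perfect $N$-modules. By Lemma 2.1, for large $w$ the map $s\colon Y_w\to Y_{w+1}$ is invertible and $N\in\operatorname{thick}(Y_w)$. Set
$$f=s^{-1}z\colon\Sigma^dY_w\to Y_w .$$
Then $f'-a$ is nilpotent, so $f$ is central by Lemma 2.1. Lemma 3.1 gives $b\in\pi_*N$ acting on $Y_w$ as $f^{p^j}$. Thus $b-a^{p^j}$ is nilpotent on $Y'_w$, and hence in $\pi_*N'$. ∎

## 4. Free algebras

Let $k=\mathbb F_p$ or $E$, and let $P=k\{y\}$ be the free $\mathbb E_\infty$-$k$-algebra on a class of positive degree.

For $k=E$, give $y$ weight one and $K(n)$-localize each weight separately. This localization makes no difference to an algebra $N$ in which $\mathfrak m$ is nilpotent, since $N\otimes_E-$ inverts $K(n)$-equivalences. *Size* means degree if $k=\mathbb F_p$, and weight if $k=E$.

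We have $k\otimes_Pk=k\{\sigma y\}$, where $|\sigma y|=|y|+1$.

**Lemma 4.1.** As an $\mathbb E_1$-$k$-algebra, $P$ is a tensor product of algebras $Q_i$ with homotopy
$$k_*[x_i],\qquad \Lambda(\theta_i),\qquad\text{or}\qquad k_*[x_i]\otimes\Lambda(\theta_i).$$
The generators have positive size, and there are finitely many of each size.

*Proof.* Since $P$ is commutative, $\mathbb E_1$-maps into it can be multiplied. A polynomial generator defines a map from a free $\mathbb E_1$-algebra. So once $\pi_*P$ is known, only exterior generators need attention.

*The case $k=\mathbb F_p$.* By [CLM], $\pi_*P$ is polynomial for $p=2$. For odd $p$ it is free graded commutative on the admissible words
$$\beta^{\epsilon_1}Q^{s_1}\cdots\beta^{\epsilon_r}Q^{s_r}y$$
in which $2s_1$ exceeds the degree of the class to which $Q^{s_1}$ is applied. Admissible means $s_{j-1}\le ps_j-\epsilon_j$.

If $\theta$ is a generator of degree $2s-1$, then $\beta Q^s\theta$ is again a generator. This is clear for $\theta=y$. If $\theta=\beta^\epsilon Q^tw$, parity gives $2t\ge|w|+\epsilon+1$, which is the required inequality $s\le pt-\epsilon$.

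The class $\theta$ defines a map to $P$ from the free $\mathbb E_2$-algebra $\mathbb F_p[\Omega^2S^{2s+1}]$. Restrict it to $\mathbb F_p[\Omega J_{p-1}S^{2s}]$, where $J_{p-1}$ is a stage of the James construction. The homotopy of this algebra is the subalgebra $\Lambda(\theta)\otimes\mathbb F_p[\beta Q^s\theta]$; see [Ra, Chapter 9]. This supplies the factors containing exterior generators.

*The case $k=E$.* For even $|y|$, the ring $\pi_*P$ is polynomial on even classes and finite free in each weight [St, §§3 and 5]. For odd $|y|$, the bar spectral sequence is then exterior on classes of filtration one, so it collapses. Thus $\pi_*P$ is torsion-free and exterior on odd classes.

For such a class $\theta$ we need an $\mathbb E_1$-map from the graded square-zero algebra $\mathbb S\oplus S^{|\theta|}$. By bar-cobar duality, this algebra has one odd $\mathbb E_1$-cell $\theta_j$ for each $j\ge1$. Rationally, $d\theta_j=\sum_{0<i<j}\theta_i\theta_{j-i}$. This sum vanishes in any commutative dga, since odd elements anticommute. So each successive obstruction is torsion, and hence zero. ∎

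**Proposition 4.2.** The augmentation $P\to k$ has Adams type. If $N$ is a ring over $P$ in which every $x_i$ is nilpotent, then $N\to N\otimes_Pk$ detects nilpotence.

*Proof.* The $P$-module $k$ has a minimal cell structure, with cells indexed by a basis of $\pi_*k\{\sigma y\}$. Let $X_r$ be the skeleton on the cells of size at most $r$. It is perfect, and $X_r\otimes_Pk$ is finite free. This proves the first claim.

Let $v\colon I\to P$ be the fiber of $P\to X_r$. Then $I$ has cells of size at most $r$, and $v\otimes_Pk=0$. Any map from a perfect $N$-module to $N$ that dies in $N\otimes_Pk$ factors through some such $v\otimes_PN$. So it suffices to show that $v\otimes_PN$ is tensor nilpotent.

Write $P=P_1\otimes_kP_2$, where $P_1$ is the product of the finitely many $Q_i$ having a generator of size at most $r$. The augmentation ideal $J$ of $P_2$ is concentrated in sizes at least $r+1$.

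Choose $q$ such that $x_i^q=0$ in $N$ for all $x_i$ occurring in $P_1$. Form a $P_1$-module $K_1$ by replacing each factor $Q_i$ containing such an $x_i$ by $Q_i/x_i^q$. Its homotopy lies in a bounded range of sizes $[0,c]$. Put $K=K_1\otimes_kP_2$. This is the tensor product over $P$ of the modules $P/x_i^q$, so $P\to N$ factors through $K$.

Filter $K_1$ by size, and filter $P_2$ by the tensor powers of $J$ over $P_2$. The product filtration $K=F^0\leftarrow F^1\leftarrow\cdots$ has two properties:

- each $F^j/F^{j+1}$ is restricted from a $k$-module along $P\to k$;
- $F^j$ is concentrated in sizes at least $(r+1)(j-c)$.

Since $v\otimes_Pk=0$, the first property lets us lift $I^{\otimes j}\to P\to K$ to $F^j$, by induction on $j$. The cells of $I^{\otimes j}$ have size at most $rj$. By the second property, the lift is null once $j>(r+1)c$. ∎

## 5. Rigidity of fat points

A *fat point* is a nonzero ring in which $p$ is nilpotent and every homotopy element is nilpotent or invertible. A *fat cover* is a cover whose target is a fat point.

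If $p$ is nilpotent in a ring, its localization at a minimal prime is a fat point. A map of fat points that is flat on homotopy is faithfully flat on homotopy, and hence is a cover.

**Lemma 5.1.** Let $P\to k$ be $\mathbb S\to k$ or $k\{y\}\to k$. Let $N$ be a fat point over $P$ such that $N\to N'=N\otimes_Pk$ detects nilpotence. If $k=E$, assume that $\mathfrak m$ is nilpotent in $N'$ and that $N$ has a unit of nonzero degree. Then $N\to N'_{\mathfrak q}$ is a fat cover for every minimal prime $\mathfrak q$.

*Proof.* Let $B$ be a nonzero weak ring over $N$, and let $J$ be the kernel of $\pi_*N'\to\pi_*(B\otimes_NN')$. It is a proper ideal by Lemma 2.1. It suffices to show that $J$ is nil.

Suppose it is not. We first find a non-nilpotent $a\in J$ with $a\otimes1-1\otimes a$ nilpotent.

*The map $\mathbb S\to E$.* Here $\pi_*(N'\otimes_NN')$ is the ring of locally constant functions from the extended Morava stabilizer group to $\pi_*N'$ [Ho]. The two maps from $\pi_*N'$ send $a$ to the constant function and to the orbit map. So orbits are finite. The ideal $J$ is stable under the group. Take the orbit of a non-nilpotent even element of $J$. Its elementary symmetric functions are invariant, lie in $J$, and cannot all be nilpotent.

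*The other cases.* Here $H=\pi_*(k\otimes_Pk)$ is the dual Steenrod algebra or $\pi_*k\{\sigma y\}$. It is a Hopf algebra over $k_*$, free as a module and connected for the size grading. The ring $\pi_*N'$ is an $H$-comodule algebra, and $J$ is a subcomodule.

Let a bar denote the quotient by nilpotent elements, and also by $\mathfrak m$ if $k=E$. Then $\bar H$ is a polynomial algebra over a graded field, so $\overline{\pi_*N'}\otimes\bar H$ is reduced. Hence $\overline{\pi_*N'}$ is an $\bar H$-comodule, and the image of $J$ is a nonzero subcomodule. Every nonzero comodule over a connected coalgebra has a nonzero primitive: take a coefficient of maximal size in the coaction of a nonzero element. Lift such a primitive to $a\in J$.

In all cases, replace $a$ by a power so that $4$ divides its degree and $a\otimes1=1\otimes a$. If $k=E$, take a further power and multiply by a unit of $N$ to reach degree zero. Proposition 3.3 gives $b\in\pi_*N$ with $b-a^{p^j}$ nilpotent. Then $b$ is not nilpotent, so it is a unit. Thus $a\in J$ is a unit, a contradiction. ∎

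**Lemma 5.2.** A fat point $N$ has $K(n)\otimes N\neq0$ for exactly one $n\in\{1,2,\dots,\infty\}$, its *height*. It has a fat cover which is an algebra over $N\otimes\tilde k$, where:

- $\tilde k=\mathbb F_p[u^{\pm1}]$ with $|u|=2$, if $n=\infty$;
- $\tilde k=E$, with $\mathfrak m$ nilpotent in the cover, if $n<\infty$.

*Proof.* By (Nil) there is a least $n$ with $K(n)\otimes N\ne0$, and $n>0$.

Suppose $n<\infty$, and take a finite spectrum $F$ and a self-map $f$ as in (Per). By (Nil), the fiber of $\mathbb S\to F\otimes F^\vee$ becomes tensor nilpotent over $N$. So $N\in\operatorname{thick}(F\otimes N)$. By Lemma 3.1, some $b\in\pi_*N$ acts on $F\otimes N$ as a power of $f$. Applying $K(n)_*$ shows that $b$ is not nilpotent. So $b$ is a unit of positive degree. Applying $K(i)_*$ now gives $K(i)\otimes N=0$ for $i>n$. Also, $\mathfrak m$ vanishes in $K(n)_*E$, so it is nilpotent in $N\otimes E$ by (Nil).

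Let $k=E$ or $\mathbb F_p$ according to the height. A map from a finite spectrum to $\mathbb S$ that is null in $k$ is zero on $K(n)_*$. By (Nil) it becomes tensor nilpotent over $N$. So $N\to N\otimes k$ detects nilpotence, and Lemma 5.1 gives a fat cover. If $n=\infty$, tensor this cover over $\mathbb F_p$ with $\tilde k$ and localize at a minimal prime. This last extension is flat. ∎

**Lemma 5.3.** Let $N$ be a fat point and $N\to M$ a ring map. Suppose $\pi_*M$ is obtained from $\Lambda=\pi_*N$ by adjoining countably many central polynomial variables $z_1,z_2,\dots$ and some exterior variables. Let $T$ be a nonzero weak ring over $M$. Then there is a ring map $M\to M'$ such that $N\to M'$ is a fat cover and $T\otimes_MM'\neq0$.

*Proof.* Choose a prime $\mathfrak q$ minimal over the annihilator of the unit of $T$. Then $T_{\mathfrak q}\neq0$, and every element of $\mathfrak q$ acts nilpotently on it.

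Put $\mathfrak q_i=\mathfrak q\cap\Lambda[z_1,\dots,z_i]$. Whenever $\mathfrak q_i\ne\mathfrak q_{i-1}[z_i]$, choose $f_i\in\mathfrak q_i$ of positive degree in $z_i$, with leading coefficient outside $\mathfrak q_{i-1}$. For other $i$, omit $f_i$. Replace each $f_i$ by a power so that (Quot) applies, and set
$$M'=\bigotimes_i M_{\mathfrak q}/f_i ,$$
with tensor products over $M_{\mathfrak q}$. Each finite subproduct has nonzero tensor product with $T$, since the $f_i$ act nilpotently on $T_{\mathfrak q}$. Hence $T\otimes_MM'\ne0$.

Let $\Lambda_i=\Lambda[z_1,\dots,z_i]_{\mathfrak q_i}/(f_j:j\le i)$. We claim that $\Lambda_i$ has exactly one prime and is flat over $\Lambda_{i-1}$. Argue by induction. If $f_i$ is omitted, $\Lambda_i$ is the localization of $\Lambda_{i-1}[z_i]$ at its minimal prime. Otherwise $f_i$ is monic over $\Lambda_{i-1}$ up to a unit. It is then a non-zero-divisor, and $\Lambda_i$ is a localization at a prime of a finite free $\Lambda_{i-1}$-algebra. This proves the claim.

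So the $f_i$ form a regular sequence, and $\pi_*M'$ is an exterior algebra over $\operatorname{colim}\Lambda_i$. It has one prime and is flat over $\Lambda$. ∎

**Theorem 5.4 (rigidity).** Let $A\to A'$ be a map of $\mathbb E_\infty$-rings, and let $B$ be a weak ring over $A$ with $B\otimes_AA'=0$. There is an integer $m$ such that every fat point $N$ which is an $\mathbb E_m$-$A$-algebra satisfies
$$N\otimes_AB=0\qquad\text{or}\qquad N\otimes_AA'=0.$$

*Proof.* By the small object argument, $A'$ is a filtered colimit of finite cell $A$-algebras. So there are maps
$$A=A_0\to A_1\to\dots\to A_c\to A',\qquad A_{i+1}=A_i\otimes_{\mathbb S\{y_i\}}\mathbb S,$$
with $y_i\in\pi_*A_i$ and $B\otimes_AA_c=0$. Choose $m$ large enough for $2c+1$ applications of Lemmas 5.1–5.3.

Suppose $N\otimes_AA'\neq0$. We construct fat covers $N\to N_i$, with $N_i$ an $A_i$-algebra, such that $N_i\otimes_{A_i}A_c\neq0$.

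Lemma 5.2 supplies $N_0$. Replace each $A_i$ by $A_i\otimes\tilde k$. Multiplying the $y_i$ by units, we may assume that they have positive degree. Let $k=\mathbb F_p$ or $E$ according to the height.

Given $N_i$, put $P=k\{y_i\}$. The ring
$$N_i\otimes_Pk=N_i\otimes_{A_i}A_{i+1}$$
is nonzero, since it maps to $N_i\otimes_{A_i}A_c$. So no polynomial generator of $\pi_*P$ is a unit in $N_i$, and all of them are nilpotent. By Proposition 4.2 and Lemma 5.1, a localization $\tilde N$ of this ring is a fat cover of $N_i$.

Since $\tilde N$ is an $A_{i+1}$-algebra, we have
$$M:=\tilde N\otimes_{A_i}A_{i+1}\simeq\tilde N\otimes_kk\{\sigma y_i\}.$$
Regard $M$ as an $A_{i+1}$-algebra through its right-hand factor. Then
$$T:=M\otimes_{A_{i+1}}A_c=\tilde N\otimes_{A_i}A_c$$
is nonzero, because $N_i\to\tilde N$ is a cover. Lemma 5.3, applied to $\tilde N\to M$ and $T$, gives $N_{i+1}$.

Finally, $N_c$ is an $A_c$-algebra, so $N_c\otimes_AB=0$. Since $N\to N_c$ is a cover, $N\otimes_AB=0$. ∎

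## 6. Periodicity and thick subcategories

Let $R$ be an $\mathbb E_\infty$-ring, and fix a finite $m$. For a perfect module $X$, apply (Quot) to the fiber of $R\to\operatorname{End}(X)$. This gives an $\mathbb E_m$-$R$-algebra $C_X$ with $\operatorname{thick}(C_X)=\operatorname{thick}(X)$.

For a nonempty set $\mathcal X$ of torsion perfect modules, form the $\mathbb E_m$-$R$-algebras
$$C=\bigotimes_{X\in\mathcal X}C_X,\qquad N=N(\mathcal X,m)=\operatorname{eq}(C\rightrightarrows C\otimes_RC).$$

**Lemma 6.1.** Let $x\in\pi_*N$ have even degree and image $c\in\pi_*C$.

1. $N[x^{-1}]$ and $C[c^{-1}]$ annihilate the same $R$-modules. The element $x$ is nilpotent, or invertible, exactly when $c$ is. In particular, $p$ is nilpotent in $N$.
2. A weak ring is annihilated by $N$ exactly when it is annihilated by a finite tensor product of members of $\mathcal X$.
3. The element $c$ is defined, and is a central self-map, on every sufficiently large finite subproduct $C_0$. If $C_0/c\in\mathcal X$, then $c$ is nilpotent in $C$.

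*Proof.* There is a fiber sequence of $N$-modules $N\to C\to C\otimes C$, and $C$ is an $N$-algebra. This gives (1), and (2) follows.

For (3), the relation $c\otimes1=1\otimes c$ holds at a finite stage. It implies that $c$ is nilpotent on $C_0\otimes X$ for $X=C_0/c$, and hence on $C_0\otimes C_X$. If $X\in\mathcal X$, this last ring maps to $C$. ∎

We write $R_{\mathcal P}$ for the finite localization of $R$ that kills a Balmer prime $\mathcal P$. Like every finite localization, it is an $\mathbb E_\infty$-$R$-algebra.

**Proposition 6.2.** Let $Z$ be perfect, and let $Y\subseteq\operatorname{supp}(R/p)$ be a subset not contained in $\operatorname{supp}Z$. There is a torsion perfect module $U$ with a central self-map $f$ such that
$$Y\subseteq\operatorname{supp}U,\qquad Y\not\subseteq\operatorname{supp}(U/f),\qquad f\otimes Z\text{ is nilpotent}.$$

*Proof.* Let $L$ be the finite localization of $R$ that kills $Z$. Choose $m$ as in Theorem 5.4 for $R\to L$ and $B=\operatorname{End}(Z)$.

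Put $W=Y\setminus\operatorname{supp}Z$. Let $\mathcal X$ consist of all torsion perfect modules whose support contains $W$, up to equivalence, and let $N=N(\mathcal X,m)$. By Lemma 6.1, $C\otimes R_{\mathcal P}\ne0$ for every $\mathcal P\in W$. In particular $N\ne0$. Choose a minimal prime $\mathfrak q$ of $\pi_*N$.

Let $x\notin\mathfrak q$ have even degree. Its image $c$ is not nilpotent, so Lemma 6.1(3) gives
$$W\not\subseteq\operatorname{supp}(C_0/c)\tag{$*$}$$
for all large $C_0$. Thus $c$ is invertible in $C\otimes R_{\mathcal P}$ for some $\mathcal P\in W$. Since $R_{\mathcal P}$ is an $L$-algebra, $N[x^{-1}]\otimes L\neq0$. Passing to the colimit gives $N_{\mathfrak q}\otimes L\ne0$.

Now $N_{\mathfrak q}$ is a fat point, so Theorem 5.4 gives $N_{\mathfrak q}\otimes\operatorname{End}(Z)=0$. Hence, for some even $x\notin\mathfrak q$ and some large $C_0$, the element $c$ is nilpotent on $C_0\otimes Z$.

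Take $U=C_0\oplus Z/p$ and $f=c\oplus0$. The map $f$ is central, because $c$ is central and $c\otimes Z$ is nilpotent. The support conditions follow from $W\subseteq\operatorname{supp}C_0$ and $(*)$. ∎

**Proof of Theorem B.** Suppose $(U,f)$ is as in Proposition 6.2 and $X\in\operatorname{thick}(U)$. Lemma 3.1 gives an $f$-map $g$ of $X$. It is central, $g\otimes Z$ is nilpotent, and
$$\operatorname{supp}(X/g)=\operatorname{supp}X\cap\operatorname{supp}(U/f).$$

For (1), take $Y=\operatorname{supp}X$. Then $X/g$ has smaller support than $X$, so $g$ is not nilpotent.

For (2), let $\mathcal M$ be the collection of generalized Moore modules whose support contains $\operatorname{supp}Z$. It contains $R/p$ and is closed under tensor products. Let $Y$ be the intersection of their supports. Complements of supports are quasi-compact. So whenever $Y\subseteq\operatorname{supp}V$ with $V$ perfect, some member of $\mathcal M$ lies in $\operatorname{thick}(V)$.

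Suppose $Y\ne\operatorname{supp}Z$. Take $(U,f)$ from Proposition 6.2, choose $X\in\mathcal M\cap\operatorname{thick}(U)$, and let $g$ be as above. Since $g\otimes Z$ is nilpotent, $X/g\in\mathcal M$. But its support does not contain $Y$, a contradiction.

Hence $Y=\operatorname{supp}Z$, and some member of $\mathcal M$ has the same support as $Z$. ∎

**Proof of Theorem A.** For a prime $\mathfrak p$ of $\pi_*R$, let $K_{\mathfrak p}$ be the Koszul $R_{\mathfrak p}$-module on finitely many even elements generating $\mathfrak p$ up to radical. We claim that
$$K_{\mathfrak p}\in\operatorname{thick}(M_{\mathfrak p})$$
for every perfect $M$ with $M_{\mathfrak p}\neq0$.

If $R_{\mathfrak p}$ is rational, this is Mathew's theorem. Otherwise replace $R$ by $R_{\mathfrak p}$, let $p$ be the residue characteristic, and put $K=K_{\mathfrak p}$. This is a torsion module.

We first show that a central self-map $f$ of $K$ is nilpotent or invertible. The graded endomorphism ring of $K$ has finite length. By Fitting's lemma, $K=K_0\oplus K_1$, with $f$ nilpotent on $K_0$ and invertible on $K_1$. Centrality forces $K_0\otimes K_1=0$.

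If both summands were nonzero, the colocalization of $R$ into $\operatorname{Loc}(K)$ would split nontrivially. But its endomorphism ring is the completion $R^\wedge_{\mathfrak p}$, whose homotopy is the graded $\mathfrak p$-adic completion of $\pi_*R$. This has no nontrivial idempotents. So $f$ is nilpotent or invertible.

If $K\notin\operatorname{thick}(M)$, Theorem B(1) now gives an invertible self-map of $K$ that is nilpotent on $K\otimes M$. Then $K\otimes M=0$, contrary to Nakayama's lemma. This proves the claim.

Return to the original $R$. Suppose $M,M'$ are perfect with $\operatorname{Supp}\pi_*M'\subseteq\operatorname{Supp}\pi_*M$, and let $L$ be the finite localization killing $M$. By the claim, $M'\otimes L\otimes K_{\mathfrak p}=0$ for every $\mathfrak p$. The $K_{\mathfrak p}$ jointly detect zero modules [HPS, §6.1]. So $M'\otimes L=0$, that is, $M'\in\operatorname{thick}(M)$.

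Every closed subset is the support of a Koszul module, so the classification follows. In particular, every perfect module generates the same thick subcategory as a Koszul module. Therefore $\operatorname{supp}M=\rho^{-1}(\operatorname{Supp}\pi_*M)$, and $\rho$ is a topological embedding. It is surjective because $\pi_*R$ is Noetherian [Ba2]. ∎

## 7. The homological spectrum

**Proof of Theorem C.** We recall Balmer's results [Ba3]. The map in question is surjective. Each homological prime has an associated weak ring, which annihilates exactly the perfect modules in its image $\mathcal P$. The weak rings of distinct homological primes have zero tensor product.

Suppose, for a contradiction, that two such weak rings $B_1,B_2$ lie over the same $\mathcal P$ and that $B_1\otimes_RB_2=0$. Replace $R$ by $R_{\mathcal P}$. Then nonzero perfect modules are closed under tensor products, and neither $B_i$ annihilates any of them.

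If $R$ is rational, this contradicts Hyslop's theorem. So assume $R/p\ne0$, and let $\mathcal X$ consist of all nonzero torsion perfect modules. By Lemma 6.1, each $N(m)=N(\mathcal X,m)$ is a fat point with $N(m)\otimes B_i\ne0$. The weak rings annihilated by $N(m)$ do not depend on $m$, so neither does its height $n$.

Put $A=R\otimes\tilde k$. Let $N$ be the fat cover of $N(m)$ given by Lemma 5.2. It is an $A$-algebra.

*Finite height.* The chromatic Nullstellensatz [BSY, §5] gives an $\mathbb E_\infty$-map from $L_{K(n)}A$ to the Lubin–Tate theory $E(D)$ of a perfect ring $D$ of Krull dimension zero, such that base change kills no nonzero $K(n)$-local algebra. Thus $N\otimes_AE(D)\ne0$.

Each residue field of $D$ is a filtered colimit of direct factors of $D$. Since $\operatorname{Spec}D$ is compact and $\mathfrak m$ is nilpotent in $N$, some residue field $F$ has $N\otimes_AE(F)\neq0$. Hence $N(m)\otimes_RE(F)\neq0$ for one $m$, and so for all $m$.

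By (Nil), no $N(m)$ annihilates the weak ring $K(n)\otimes B_i$. Theorem 5.4 therefore gives
$$K(n)\otimes B_i\otimes_RE(F)\ne0 .$$
So $B_i\otimes_RE(F)/\mathfrak m\ne0$ for $i=1,2$. But $E(F)/\mathfrak m$ is an associative $R$-algebra whose homotopy is a graded field. The Künneth formula gives $B_1\otimes_RB_2\neq0$, a contradiction.

*Infinite height.* Consider the weak ring
$$B=(B_1\otimes\tilde k)\otimes_{\tilde k}(B_2\otimes\tilde k)\quad\text{over}\quad A^e=A\otimes_{\tilde k}A .$$
It is killed by base change along the multiplication $A^e\to A$. We contradict Theorem 5.4 by constructing fat points over $A^e$, of arbitrarily high commutativity, that annihilate neither $B$ nor $A$.

Put $\Lambda=\pi_*N$ and $V_i=\pi_*(N\otimes_RB_i)\neq0$. Lift a transcendence basis of the residue field of $\pi_0N$ over $\mathbb F_p$ to elements $t_j\in\pi_0N$. Then $\Lambda$ contains the graded field $F=\mathbb F_p(t_j)_j[u^{\pm1}]$ and is integral over it.

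Let $\delta_j=t_j\otimes1-1\otimes t_j$. Using (Quot) with a suitable exponent $q$, form the ring
$$M=\bigotimes_j(N\otimes_{\tilde k}N)/\delta_j^q ,$$
with tensor products over $N\otimes_{\tilde k}N$. The $\delta_j^q$ form a regular sequence in $F\otimes_{\tilde k_*}F$. Both $\Lambda\otimes_{\tilde k_*}\Lambda$ and $V_1\otimes_{\tilde k_*}V_2$ are free over this ring. Therefore
$$\pi_*M=(\Lambda\otimes_{\tilde k_*}\Lambda)/(\delta_j^q),\qquad \pi_*(M\otimes_{A^e}B)=(V_1\otimes_{\tilde k_*}V_2)/(\delta_j^q).$$

The first ring surjects onto $\Lambda\otimes_F\Lambda$ with nil kernel. The latter is integral over $F$, so every prime of $\pi_*M$ is minimal.

The second module surjects onto $V_1\otimes_FV_2$. This contains $(\Lambda/J_1)\otimes_F(\Lambda/J_2)$, where $J_i$ is the annihilator of the unit in $V_i$. Each $J_i$ is proper, and hence nil. So $M_{\mathfrak q}\otimes_{A^e}B\ne0$ for every prime $\mathfrak q$.

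Finally, multiplication $N\otimes_AN\to N$ sends every $\delta_j$ to zero, so $M\otimes_{A^e}A\ne0$. Choose $\mathfrak q$ with $M_{\mathfrak q}\otimes_{A^e}A\ne0$. Then $M_{\mathfrak q}$ is the required fat point. Its commutativity grows with $m$, so this contradicts Theorem 5.4. ∎

**Proof of Corollary D.** Barthel, Heard, Sanders and Zou [BHSZ] prove two facts. Homological stratification descends along any family of geometric functors with $\mathbb 1\in\operatorname{Loc}^\otimes(\bigoplus_i g_i\mathbb 1)$. A category with weakly Noetherian spectrum is stratified if and only if it is homologically stratified and satisfies the nerves of steel condition. Theorem C supplies that condition, and Theorem A gives the last assertion. ∎
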